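\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Differentiability of the entropy of the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kolmogorov--Sinai entropy of the stadium billiard as a function of the length of the flat sides. We prove that it is continuously differentiable at every positive length and that its derivative is locally Lipschitz, both for the flow and for the collision map. No parameter is excluded, although the system is non-uniformly hyperbolic and its invariant directions are discontinuous. We also show that the unstable direction has bounded variation along the fibres of a natural section and depends Lipschitz continuously on the length in the $L^1$ norm. Finally, we give a formula for the derivative and deduce that the entropy of long stadia is strictly decreasing.
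\end{abstract}

\subjclass[2020]{37C83, 37A35, 37D25}
\keywords{Stadium billiard, metric entropy, Lyapunov exponent, non-uniform hyperbolicity, regularity in parameters}

\maketitle

\section{Introduction}

The dependence of entropy on the dynamics is well understood in the uniformly hyperbolic setting. Knieper and Weiss \cite{KW89} proved that the Liouville entropy of a negatively curved surface is a differentiable function of the metric, and the works of Katok, Knieper, Pollicott and Weiss \cite{KKPW89}, Contreras \cite{Co92} and Ruelle \cite{Ru97} treat general Anosov systems and Axiom A attractors. These results rely on structural stability. Beyond uniform hyperbolicity, differentiability of Lyapunov exponents has been obtained in the presence of a dominated splitting \cite{Do04,SVV}. Without domination even continuity may fail, as it does in the $C^1$ topology \cite{Bo02}.

Chaotic billiards with their Liouville measure fall outside this theory, since they have singularities and their invariant directions are not continuous. Some regularity results are available when the boundary is dispersing. Demers and Zhang \cite{DZ13} proved H\"older stability of the spectral data of the periodic Lorentz gas, Canestrari \cite{Ca26} obtained linear response for the opening of a small hole, and Al Dowais \cite{AD23} proved differentiability of the Lyapunov exponent for open billiards without eclipse, which are uniformly hyperbolic.

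The basic example with focusing boundary is the stadium of Bunimovich \cite{Bu79}: two semicircles of radius one joined by two segments of length $\ell$. Its entropy was computed numerically as a function of $\ell$ by Benettin and Strelcyn \cite{BS78}. Wojtkowski \cite{Wo86} obtained lower bounds, and Chernov \cite{Ch91,Ch97} established the entropy formula and studied the asymptotic behavior. Whether this function is differentiable seems to have remained open. We are not aware of any earlier Lipschitz or H\"older estimate. There are several obstacles. The symbolic dynamics changes with $\ell$ \cite{HC95}, the stable and unstable directions jump along infinitely many curves which move with $\ell$, and the bouncing ball orbits make the hyperbolicity non-uniform and the mixing polynomial \cite{Ma04,CZ05}.

In this article we answer the question affirmatively and obtain one further order of regularity: the entropy is locally of class $C^{1,1}$ on $(0,\infty)$.

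Our strategy is as follows. The difference between the entropies of two stadia is given by an exact formula which pairs the unstable direction of one with the stable direction of the other. Pairings of this kind were used for dominated splittings in \cite{DP02,Do04,SVV}, and Saghin, Valenzuela-Henr\'iquez and V\'asquez \cite{SVV} found that the H\"older exponents of the two bundles add up in the regularity of the Lyapunov exponent. Here the bundles are discontinuous, and transversality takes the place of H\"older continuity. We prove that the unstable direction jumps along increasing curves and the stable direction along decreasing curves, and that the sizes of the jumps are summable over all curves, however short. A perturbation of size $t$ sweeps out thin strips around these curves, and two transversal strips meet in a set of area $O(t^2)$. This gives a bound for the second differences of the entropy.

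Summability comes from a growth lemma of the type used by Chernov and Zhang \cite{CZ05,CZ07} and, with weights, by Baladi and Demers \cite{BD22}. We need it uniformly in $\ell$, and we derive it from an elementary inequality at the points where the arcs meet the segments. To compare the invariant directions of two stadia we sum one-step errors, measured in a weak norm, along a contracting recursion. This is the usual remedy when an operator depends regularly on the dynamics only with a loss of smoothness, as in Keller and Liverani \cite{KL99} and Bomfim, Castro and Varandas \cite{BCV16}.

Section~\ref{s.statements} contains the setting and the main results. In Section~\ref{s.prelim} we describe the return map and prove the growth lemma. Section~\ref{s.directions} is devoted to the regularity of the invariant directions. The differentiability of the entropy is proved in Section~\ref{s.diff}, and long stadia are discussed in Section~\ref{s.long}.

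\section{Statement of the main results}\label{s.statements}

\subsection{Setting}

For $\ell>0$ let $Q_\ell$ be the set of points of the plane at distance at most one from the segment $[0,\ell]\times\{0\}$. It is the union of a rectangle and two half-discs, which we call the \emph{caps}. Let $h(\ell)$ be the entropy of the unit speed billiard flow in $Q_\ell$ for the normalized Liouville measure, and let $h_T(\ell)$ be the entropy of the collision map for its smooth invariant probability measure.

Consider an orbit which leaves the left cap through the point $(0,y)$ with velocity $(\cos\theta,\sin\theta)$, and put $m=y\cos\theta$. The pair $(m,\theta)$ ranges over the convex domain
$$
D=\{|\theta|<\pi/2,\ |m|<\cos\theta\}=\{|m|<1,\ |\theta|<\alpha\},\qquad \alpha=\arccos|m|.
$$
We write $d\mu=dm\,d\theta=\cos\theta\,dy\,d\theta$, so that $\mu(D)=4$, and $\nu=\sqrt{1-m^2}=\sin\alpha$. Define
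\begin{align*}
\Phi_\ell(m,\theta)&=(m+\ell\sin\theta-2k\cos\theta,\ \theta),\\
\Psi(m,\theta)&=(m,\ \theta+2\arcsin m-2j\alpha),
\end{align*}
where $k$ is the integer nearest to $(y+\ell\tan\theta)/2$ and $j$ is the integer nearest to $(\theta+2\arcsin m)/(2\alpha)$. Each map is defined where the nearest integer is unique. The first describes the flight through the rectangle and the second the passage through a cap. Both are invertible almost everywhere on $D$ and preserve $\mu$. We have $k\theta\ge0$ and $jm\ge0$, and
$$
D\Phi_\ell=\begin{pmatrix}1&\tau_\ell\\0&1\end{pmatrix},\quad
D\Psi=\begin{pmatrix}1&0\\\rho&1\end{pmatrix},\quad
\tau_\ell=\ell\cos\theta+2k\sin\theta,\quad \rho=\frac{2(1+|j|)}{\nu}.
$$
Put $F_\ell=\Psi\circ\Phi_\ell$, and let $D_\ell$ be the set of points at which all backward iterates of $F_\ell$ are defined. The \emph{slope} of a vector $(dm,d\theta)$ is $dm/d\theta$. The unstable direction of $F_\ell$ has slope $a_\ell:D_\ell\to(0,1/2)$, the solution of
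\begin{equation}\label{eq.a}
a_\ell\circ F_\ell=\frac{a_\ell+\tau_\ell}{1+(a_\ell+\tau_\ell)\,\rho\circ\Phi_\ell}.
\end{equation}
The function
$$
A_\ell(y,\theta)=a_\ell(y\cos\theta,\theta)+y\sin\theta,\qquad |y|<1,
$$
is the signed distance from the focusing point of the unstable wave front to the point $(0,y)$. We extend it with period $2$ in $y$.

\subsection{The entropy formula}

We use only the following classical facts from the theory of billiards, see \cite{KS86,Ch91,Ch97,CM06}.

\begin{theorem}\label{t.pesin}
The entropy $h(\ell)$ is the Liouville average of the largest Lyapunov exponent of the billiard flow in $Q_\ell$. Moreover, $h_T(\ell)$ is the product of $h(\ell)$ and the mean free path $\pi(\pi+2\ell)/(2\pi+2\ell)$.
\end{theorem}

As we check in Lemma~\ref{l.entropy}, this gives
\begin{equation}\label{eq.hH}
h(\ell)=\frac{H(\ell)}{\pi(\pi+2\ell)},\qquad h_T(\ell)=\frac{H(\ell)}{2\pi+2\ell},
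\end{equation}
where
$$
H(\ell)=\int_D\log\big(1+(a_\ell+\tau_\ell)\,\rho\circ\Phi_\ell\big)\,d\mu .
$$

\subsection{Statement of the main results}

Our first result concerns the regularity of the entropy.

\begin{maintheorem}\label{thm.A}
The functions $h$, $h_T$ and $H$ are continuously differentiable on $(0,\infty)$, and their derivatives are Lipschitz on every compact subinterval. In particular they are twice differentiable at Lebesgue almost every $\ell$.
\end{maintheorem}

The second result describes the unstable direction. It also shows that the entropy can be differentiated with the function $A_\ell$ kept frozen.

\begin{maintheorem}\label{thm.B}
For every compact interval $I\subset(0,\infty)$ there is $C>0$ such that the following hold for all $\ell,\ell'\in I$.
\begin{enumerate}
\item[(i)] For every $\theta$, the variation of $A_\ell(\cdot,\theta)$ over one period, taken on the set where it is defined, is at most $C$.
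\item[(ii)] $\int_D|a_{\ell'}-a_\ell|\,d\mu\le C|\ell'-\ell|$.
\item[(iii)] The derivative $H'(\ell)$ is equal to
$$
\frac{d}{ds}\Big|_{s=\ell}\int_{-\pi/2}^{\pi/2}\int_{-1}^{1}
\log\Big(\frac{s}{\cos\theta}+A_\ell(y,\theta)+A_\ell(-y-s\tan\theta,\theta)\Big)\cos\theta\,dy\,d\theta .
$$
\end{enumerate}
\end{maintheorem}

As an application we obtain the monotonicity of the entropy for long stadia.

\begin{maintheorem}\label{thm.C}
As $\ell\to\infty$ one has $H'(\ell)=4/\ell+O(\ell^{-2})$ and
$$
h'(\ell)=-\frac{2\log\ell}{\pi\ell^2}+O(\ell^{-2}),\qquad
h_T'(\ell)=-\frac{2\log\ell}{\ell^2}+O(\ell^{-2}).
$$
Hence $h$ and $h_T$ are strictly decreasing on some half-line.
\end{maintheorem}

\section{Preliminaries}\label{s.prelim}

Fix $\ell_->0$. In this section and in Subsection~\ref{ss.point} we assume $\ell\ge\ell_-$, and the positive constants $c$ and $C$ depend only on $\ell_-$. We drop the index $\ell$ when no confusion is possible. Put
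$$
\tau_0=\min\Big\{1,\ \ell_-^2\big/\sqrt{\ell_-^2+16}\Big\},\qquad\lambda=1+2\tau_0 .
$$
For $n\in\Z$ we then have
\begin{equation}\label{eq.tau0}
\ell\cos\theta+|n\sin\theta|\ge\tau_0\qquad\text{if } n\ne0\ \text{ or }\ \ell_-|\tan\theta|\le4 .
\end{equation}

\subsection{The return map}

\begin{lemma}\label{l.basic}
The following estimates hold, with $N=1+|j|$.
\begin{enumerate}
\item[(a)] $\tau\ge\tau_0$, \ $\tau\ge c\ell/\cos\theta$, \ $\tau\ge c(\ell+|k|)$ \ and \ $|\partial_\theta\tau|\le2$.
\item[(b)] $\rho\ge2/\nu\ge 2$, \ $N^2/2\le\rho\le4N^2$, \ $N\nu\le\pi$ \ and \ $|\partial_m(1/\rho)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=0$ then $\ell|\tan\theta|<2$, so $\tau\ge\tau_0$ follows from \eqref{eq.tau0} in all cases. Let $y'=y+\ell\tan\theta-2k\in(-1,1)$ be the $y$-coordinate of the image. Then
\begin{equation}\label{eq.tau}
\tau=\frac{\ell}{\cos\theta}+(y-y')\sin\theta,\qquad \partial_\theta\tau=(y-y')\cos\theta .
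\end{equation}
Hence $\tau\ge\max\{\tau_0,\ell/\cos\theta-2\}\ge c\ell/\cos\theta$. Since $2|k|<2+\ell/\cos\theta$, item (a) follows.

The map $\Psi$ changes $\theta$ by $\pm(\pi-2N\alpha)$, so $|\pi-2N\alpha|<2\alpha$. As $N\ge1$, this gives $\pi/4\le N\alpha\le\pi$ and therefore $1/2\le N\nu\le\pi$. Item (b) follows from $\rho=2N/\nu$ and $|\partial_m(1/\rho)|=|m|/(2N\nu)$.
\end{proof}

By the lemma, the map $a\mapsto(a+\tau)/(1+\rho(a+\tau))$ sends $[0,\infty)$ into $(0,1/\rho)$ and contracts by the factor $\lambda^{-2}$. So \eqref{eq.a} has a unique solution with values in $(0,1/2)$, and $a<1/(\rho\circ\Psi^{-1})$. The involution $R(m,\theta)=(-m,\theta)$ reverses both maps. Indeed, one checks from the definitions that
\begin{equation}\label{eq.rev}
R\Phi R=\Phi^{-1},\qquad R\Psi R=\Psi^{-1},\qquad \tau\circ R\circ\Phi=\tau,\qquad\rho\circ R\circ\Psi=\rho .
\end{equation}

\begin{lemma}\label{l.entropy}
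The formulas \eqref{eq.hH} hold.
\end{lemma}

\begin{proof}
Consider the section formed by the unit vectors which are based on the diameter of a cap and point into the rectangle. Almost every orbit crosses it. The half-turn about the centre of $Q_\ell$ identifies its two components, and the Liouville flux through each of them is $\mu$.

For an oriented line of direction $\theta$, the number $m$ is its signed distance from the centre of the cap. Unfold the reflections in the flat sides. The line $(m,\theta)$ then enters the copy of the right cap centred at $(\ell,2k)$, and its coordinates with respect to this centre are $\Phi(m,\theta)$.

Suppose now that a line $(m,\theta)$ with $m>0$ enters the right cap. Each reflection in the semicircle preserves $m$ and subtracts $2\alpha$ from $\theta$. After $N$ reflections and a half-turn, the direction is
$$
\theta+\pi-2N\alpha=\theta+2\arcsin m-2(N-1)\alpha .
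$$
The orbit leaves the cap as soon as this angle belongs to $(-\alpha,\alpha)$. So the passage through the cap is given by $\Psi$, and the case $m<0$ is symmetric.

Folding back may add the symmetry $(m,\theta)\mapsto(-m,-\theta)$, which commutes with $\Phi$ and $\Psi$. Thus the $n$-th return to the section is $\pm F^n$. The matrix $DF$ multiplies the second component of the unstable vector $(a,1)$ by $1+(a+\tau)\rho\circ\Phi$, and the logarithm of this factor is integrable by \eqref{eq.tau} and Lemma~\ref{l.basic}(b). Hence the positive exponent of the return map has integral $2H(\ell)$ over the section. The volume of the phase space is $2\pi(\pi+2\ell)$, and Theorem~\ref{t.pesin} finishes the proof.
\end{proof}

\subsection{Admissible curves and distortion}

Fix $\kappa\ge1$ such that $(\kappa+2)\lambda^{-3}+1/2\le\kappa$. We consider $C^2$ graphs $m=m(\theta)$ over open intervals, contained in $D$. Such a graph is a \emph{$u$-curve} if $0\le m'\le1/2$ and $|m''|\le\kappa$. It is a \emph{$v$-curve} if $m'\ge\tau_0$ and $|m''|\le\kappa+2$. We write $|\gamma|$ for the length of the interval of definition of $\gamma$, and we integrate along $\gamma$ with respect to $d\theta$. For odd $p$ define the following subsets of $D$:
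$$
U_p=\{\theta-2\arcsin m=p\alpha\},\qquad V_p=\{m=\ell\sin\theta-p\cos\theta\}.
$$
The map $\Psi^{-1}$ is undefined exactly on $\bigcup_pU_p$, and $\Phi^{-1}$ exactly on $\bigcup_pV_p$.

\begin{lemma}\label{l.curves}
\begin{enumerate}
\item[(a)] Along a $u$-curve, $k$ is defined off a countable set and is nondecreasing. Each of its level sets is an arc which $\Phi$ maps onto a $v$-curve.
\item[(b)] Along a $v$-curve, $j$ is defined off a countable set and is nondecreasing. Each of its level sets is an arc which $\Psi$ maps onto a $u$-curve.
\item[(c)] Each $U_p$ is a $u$-curve and each $V_p$ is a $v$-curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p>0$ be odd; negative $p$ are treated by symmetry. The inequality $y+\ell\tan\theta\ge p$ forces $\theta>0$. It reads $m+\ell\sin\theta-p\cos\theta\ge0$, and for $\theta>0$ the left-hand side increases strictly along a $u$-curve. Likewise $\theta+2\arcsin m-p\alpha\ge0$ forces $m>0$, and there the left-hand side increases strictly along a $v$-curve. This proves the assertions about $k$ and $j$.

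The image under $\Phi$ has slope $m'+\tau$, so (a) follows from Lemma~\ref{l.basic}(a). If a $v$-curve has slope $\xi$, its image under $\Psi$ has slope $a_1=\xi/(1+\rho\xi)<1/\rho$, and the new angle $\theta_1$ satisfies $d\theta_1=(1+\rho\xi)\,d\theta$. Therefore
$$
\Big|\frac{da_1}{d\theta_1}\Big|\le\frac{|\xi'|}{(1+\rho\xi)^3}+a_1^2|\partial_m\rho|\frac{\xi}{1+\rho\xi}\le\frac{\kappa+2}{\lambda^3}+\frac12\le\kappa .
$$
Finally, $U_p$ is the graph of $\sin\frac{\theta-p\pi/2}{p+2}$ over $(-\frac{\pi}{p+3},\frac{\pi}{p+1})$. The curve $V_p$ lies over the interval $|\ell\tan\theta-p|<1$, where $m'=\ell\cos\theta+p\sin\theta\ge\tau_0$ and $m''=-m$.
\end{proof}

For a $u$-curve $\gamma$ and $n\ge0$, let $\cP_n(\gamma)$ be the family of maximal subarcs on which $F^n$ is defined. By the lemma these arcs cover $\gamma$ up to a countable set, their images under $F^n$ are $u$-curves, and each sequence of $n$ pairs $(k,j)$ is the itinerary of at most one of them.

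Let $q_n(x)$ be the lower right entry of $DF^n(x)$. All entries of this matrix are nonnegative and its determinant is one. Since its rightmost factor is $D\Phi$, its lower left entry is at most $q_n/\tau_0$. Hence the second component $\Lambda_n$ of $DF^n(x)(a,1)$ satisfies
\begin{equation}\label{eq.q}
\lambda^n\le q_n\le\Lambda_n\le Cq_n\qquad\text{for } 0\le a\le1/2 .
\end{equation}
The action of $DF^n$ on slopes has derivative $\Lambda_n^{-2}$ at $a$. We call a segment \emph{horizontal} if $\theta$ is constant on it.

\begin{lemma}\label{l.distortion}
Suppose that $J\in\cP_n(\gamma)$ for a $u$-curve $\gamma$, or that $J=F^{-n}S$ for a horizontal segment $S$ on which $F^{-n}$ is defined. Then $\sup_Jq_n\le C\inf_Jq_n$.
\end{lemma}

\begin{proof}
Write $F^ix=(m_i,\theta_i)$ for $x\in J$. The function $q_n$ is a polynomial with nonnegative coefficients in the $2n$ values of $\tau$ and $\rho$ along the orbit, and it is affine in each of them. Hence $|d\log q_n|$ is at most the sum of the corresponding terms $|d\tau|/\tau$ and $|d\rho|/\rho$. By Lemma~\ref{l.basic}, at step $i$ these satisfy
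$$
\frac{|d\tau|}{\tau}\le\frac{2|d\theta_i|}{\tau_0},\qquad
\frac{|d\rho|}{\rho}\le\rho\,|dm_{i+1}|=|d\theta_{i+1}-d\theta_i| .
$$
In the first case $|d\theta_{i+1}|\ge\lambda|d\theta_i|$. In the second case $d\theta_n=0$, the differentials $dm_i$ and $d\theta_i$ have opposite signs, and $|dm_i|\ge\tau_0|d\theta_i|$. This gives $|d\theta_i|\ge\lambda|d\theta_{i+1}|$. In both cases each $\theta_i$ is monotone along $J$, so $\sum_i\int_J|d\theta_i|\le\pi/(1-\lambda^{-1})$.
\end{proof}

\subsection{A growth lemma}

The next estimate counts all arcs, regardless of their length.

\begin{proposition}\label{p.growth}
For every $\ell\ge\ell_-$ and every $u$-curve $\gamma$,
$$
\sum_{n\ge0}\ \sum_{J\in\cP_n(\gamma)}\sup_Jq_n^{-2}\le C .
$$
\end{proposition}

\begin{proof}
The number $q_n$ is at least the product of the values of $\tau\rho$ along the orbit. By Lemma~\ref{l.basic}, the inner sum is therefore at most
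$$
\Big(C\sum_{k,j}(\ell+|k|)^{-2}(1+|j|)^{-4}\Big)^n\le(C/\ell)^n .
$$
This settles the case where $\ell$ exceeds some $\ell_+$ depending only on $\ell_-$. From now on $\ell\in[\ell_-,\ell_+]$.

\smallskip\noindent\emph{Step 1: an adapted weight.} On the closure of $D$ define the Lipschitz function
$$
\omega(m,\theta)=\frac2\ell\max\{|m+\ell\sin\theta|-\cos\theta,\ 0\}.
$$
It satisfies $0\le\omega\le2|\sin\theta|$ and vanishes where $k=0$. At the points of $\partial D$ with $m\theta>0$ it equals $2|\sin\theta|=2\nu$. If $k\ne0$ then
$\tau-\omega\ge\ell\cos\theta+(2|k|-2)|\sin\theta|$, and $\ell|\tan\theta|<4$ when $|k|=1$. So \eqref{eq.tau0} gives $\tau-\omega\ge\tau_0$ everywhere. For $0\le a\le1/2$ put $\chi(x,a)=a+\omega(x)+\tau_0/2$. Then $\tau_0/2\le\chi\le3$ and $\chi+\tau_0/2\le a+\tau$, so
\begin{equation}\label{eq.eta0}
\frac{\chi(x,a)}{a+\tau(x)}\le\eta_0:=\frac6{6+\tau_0}<1 .
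\end{equation}
At a point $x$ of a $u$-curve with slope $a$, put $\xi=a+\tau(x)$, evaluate $\rho$ and $\nu$ at $\Phi x$, and let $a_1=\xi/(1+\rho\xi)$. Define
$$
g(x)=\frac{\chi(x,a)}{\chi(Fx,a_1)\,(1+\rho\xi)^2}.
$$

\smallskip\noindent\emph{Step 2: there are $\delta>0$ and $\eta_1<1$ such that}
\begin{equation}\label{eq.onestep}
\sum_{J\in\cP_1(\gamma)}\sup_Jg\le\eta_1\qquad\text{\emph{for every $u$-curve with} }|\gamma|\le\delta .
\end{equation}
We have $g\le C(1+|k|)^{-2}(1+|j|)^{-4}$. Choose $K$ so that the arcs with $\max\{|k|,|j|\}>K$ contribute at most $(1-\eta_0)/2$, and call the other arcs \emph{principal}.

Where $|k|\le K$, the angle $\theta$ stays away from $\pm\pi/2$. Where $|j|\le K$, the coordinate $m$ stays away from $\pm1$. So the two functions whose nearest integers are $k$ and $j$ are uniformly Lipschitz along the corresponding arcs. If $\delta$ is small, then $k$ takes at most two values in $[-K,K]$ on $\gamma$. For each of them, $j$ takes at most two values in $[-K,K]$. In both cases the two values are consecutive.

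Let $o(1)$ denote quantities which tend to zero with $\delta$, uniformly in $\gamma$ and $\ell$. By the curvature bounds, $\chi(x,a)$, $\xi$ and $\nu$ oscillate by $o(1)$ on each level set of $k$ with $|k|\le K$. The same is true of $\rho$ and $\chi(Fx,a_1)$ on each principal arc. Up to $o(1)$ we may thus replace suprema by one-sided limits at endpoints. We use twice the inequality
\begin{equation}\label{eq.junction}
\frac{\nu}{\nu+2z}+\frac{z}{z+2\nu}=\frac{2\nu^2+2\nu z+2z^2}{2\nu^2+5\nu z+2z^2}\le1,\qquad \nu,z>0 .
\end{equation}

Fix $k$. We claim that the principal arcs with this value of $k$ contribute at most
\begin{equation}\label{eq.fixedk}
\frac{\chi(x,a)}{\xi(1+2\xi/\nu)}+o(1).
\end{equation}
If there is only one such arc, this follows from $\chi(Fx,a_1)\ge a_1$ and $\rho\ge2/\nu$. Suppose that there are two, and evaluate at their common endpoint. By symmetry assume that $m>0$ at its image under $\Phi$. The indices are then $j\ge0$ and $j+1$, with coefficients $\rho$ and $\rho+2/\nu$. Put $z=\xi/(1+\rho\xi)$.

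On the first arc, $Fx$ tends to the boundary point $(m,\alpha)$, where $\omega=2\nu$. On the second arc we use $\chi(Fx,a_1)\ge a_1$ again. The two limits of $g/\chi(x,a)$ add up to at most
$$
\frac1{(1+\rho\xi)^2(z+2\nu)}+\frac1{\xi(1+\rho\xi+2\xi/\nu)}
=\frac1{\xi(1+\rho\xi)}\Big(\frac z{z+2\nu}+\frac\nu{\nu+2z}\Big).
$$
Now \eqref{eq.junction} and $\rho\ge2/\nu$ prove the claim.

It remains to sum \eqref{eq.fixedk} over $k$. If there is one value of $k$, we get at most $\eta_0+o(1)$ by \eqref{eq.eta0}. If there are two, evaluate at the common endpoint. The two limits of $\Phi x$ are $(\pm\cos\theta,\theta)$, so $\nu=|\sin\theta|$ for both, and the two slopes are $\xi$ and $\xi+2\nu$. By \eqref{eq.junction} and \eqref{eq.eta0},
$$
\frac{\chi}{\xi(1+2\xi/\nu)}+\frac\chi{\xi+2\nu}=\frac\chi\xi\Big(\frac\nu{\nu+2\xi}+\frac\xi{\xi+2\nu}\Big)\le\eta_0 .
$$
The sum in \eqref{eq.onestep} is thus at most $(1+\eta_0)/2+o(1)$, which proves Step 2.

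\smallskip\noindent\emph{Step 3: iteration.} Let $\gamma$ be any $u$-curve. Along $\gamma$ let $\Lambda_n$ be the expansion of the angle under $F^n$, and let $a_n$ be the slope of the image. Put
$$
g_n=\chi(F^nx,a_n)^{-1}\Lambda_n^{-2},\qquad Z_n=\sum_{J\in\cP_n(\gamma)}\sup_Jg_n .
$$
Then $g_n$ is comparable to $q_n^{-2}$, and $g_{n+1}=g_n\cdot g\circ F^n$. Cut each curve $F^nJ$ into at most $1+|F^nJ|/\delta$ arcs of length at most $\delta$, and apply \eqref{eq.onestep} to each of them. By \eqref{eq.q} and Lemma~\ref{l.distortion} we have $|F^nJ|\sup_Jg_n\le C\lambda^{-n}|J|$. Hence
$$
Z_{n+1}\le\eta_1\sum_{J\in\cP_n(\gamma)}\Big(1+\frac{|F^nJ|}{\delta}\Big)\sup_Jg_n\le\eta_1Z_n+C\lambda^{-n}.
$$
Since $Z_0\le2/\tau_0$, the series $\sum_nZ_n$ is uniformly bounded.
\end{proof}

\section{Regularity of the invariant directions}\label{s.directions}

\subsection{Dependence on the point}\label{ss.point}

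We first list the curves along which $a_\ell$ may jump. The \emph{seeds} are the following weighted $u$-curves:
\begin{itemize}
\item the curves $U_p$, with weight $p^{-2}$;
\item the images under $\Psi$ of the level sets of $j$ in $V_p$, with weight $p^{-2}(1+|j|)^{-4}$.
\end{itemize}
Let $\cJ_\ell$ be the indexed family of all $u$-curves $\sigma=F^nJ$, where $n\ge0$ and $J\in\cP_n(\sigma_0)$ for a seed $\sigma_0$. To such a curve we give the weight $w_\sigma=w_{\sigma_0}\sup_Jq_n^{-2}$. The union of these curves is $D\setminus D_\ell$, and Proposition~\ref{p.growth} gives
\begin{equation}\label{eq.weights}
\sum_{\sigma\in\cJ_\ell}w_\sigma\le C .
\end{equation}

\begin{proposition}\label{p.jumps}
Let $x=(m,\theta)$ and $x'=(m',\theta)$ belong to $D_\ell$, and let $S$ be the segment joining them. Then
$$
|a_\ell(x)-a_\ell(x')|\le C|m-m'|+C\sum_{\sigma\in\cJ_\ell,\ \sigma\cap S\ne\emptyset}w_\sigma .
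$$
\end{proposition}

\begin{proof}
Assume $x\ne x'$. Along $S$, the map $F^{-i}$ expands the coordinate $m$ by $q_i\circ F^{-i}\ge\lambda^i$. So there is a largest $n\ge0$ such that $F^{-n}$ is defined on all of $S$. Let $x_n$ and $x_n'$ be the endpoints of $S_n=F^{-n}S$, and let $L$ be the difference of their $m$-coordinates in absolute value. We claim that
\begin{equation}\label{eq.seeds}
|a(x_n)-a(x_n')|\le CL+C\sum_{\text{seeds }\sigma_0\text{ meeting }S_n}w_{\sigma_0}.
\end{equation}

Suppose first that $S_n$ meets some $U_p$. Let $N$ be the smaller of the values of $1+|j|$ at $\Psi^{-1}x_n$ and $\Psi^{-1}x_n'$. Since $a<1/(\rho\circ\Psi^{-1})$, the left-hand side of \eqref{eq.seeds} is at most $2N^{-2}$. If we follow $S_n$ from the endpoint which gives $N$, the first curve $U_p$ that we meet has $|p|\le2N-1$. This proves \eqref{eq.seeds} in this case.

Otherwise $j$ is constant on the compact arc $S'=\Psi^{-1}S_n$. By the maximality of $n$, this arc meets some $V_p$. It is strictly decreasing, so it meets each $V_p$ at most once. Put $N=1+|j|$ and $\hat\tau=\tau\circ\Phi^{-1}$. At the endpoints we have $a\circ\Psi=1/(\rho+1/\xi)$ with $\hat\tau<\xi<\hat\tau+1/2$. Writing $\Delta$ for the difference between the two endpoints of $S'$, Lemma~\ref{l.basic}(b) gives
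$$
|a(x_n)-a(x_n')|\le|\Delta(1/\rho)|+CN^{-4}|\Delta(1/\xi)|\le L+CN^{-4}|\Delta(1/\xi)| .
$$
Along $S_n$ we have $|d\theta|\le|dm|/\tau_0$, so the angle varies by at most $CN^2L$ along $S'$. Between crossings, $|d(1/\hat\tau)|\le C|d\theta|$. On both sides of $V_p$ we have $\hat\tau\ge c|p|$, so $1/\hat\tau$ jumps there by at most $Cp^{-2}$. Each endpoint of $S'$ lies in a level set of $k\circ\Phi^{-1}$ adjacent to a crossed curve $V_p$, and there $|1/\xi-1/\hat\tau|\le Cp^{-2}$. Altogether
$$
|\Delta(1/\xi)|\le CN^2L+C\sum_{V_p\cap S'\ne\emptyset}p^{-2},
$$
and \eqref{eq.seeds} follows.

We now transport this estimate to $S$. For $z\in S$ write $z_i=F^{-i}z=(m_i,\theta_i)$ and $q_i=q_i(z_i)$. Set $\tilde a_n=a(x_n)$, a constant, and define backwards
$$
\tilde a_{i-1}(z)=\frac1{\rho(\Phi z_i)+1/(\tau(z_i)+\tilde a_i(z))},\qquad 1\le i\le n .
$$
Then $\tilde a_0(x)=a(x)$. The derivative of $\tilde a_0$ with respect to $\tilde a_i$ or to $\tau(z_i)$ is at most $q_i^{-2}$. Its derivative with respect to $1/\rho(\Phi z_i)$ is at most $q_{i-1}^{-2}$. Moreover $|dm_i|=q_i|dm_0|$ and $|d\theta_i|\le q_i|dm_0|/\tau_0$. By Lemma~\ref{l.basic},
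$$
|d\tilde a_0|\le\sum_{i=1}^n\big(2q_i^{-2}|d\theta_i|+q_{i-1}^{-2}|dm_{i-1}|\big)\le C\sum_{i\ge0}\lambda^{-i}|dm_0| .
$$
Since $|\tilde a_0(x')-a(x')|\le q_n(x_n')^{-2}|a(x_n)-a(x_n')|$, we obtain
$$
|a(x)-a(x')|\le C|m-m'|+q_n(x_n')^{-2}|a(x_n)-a(x_n')| .
$$
Insert \eqref{eq.seeds}. By Lemma~\ref{l.distortion}, $L\le Cq_n(x_n')|m-m'|$. If a seed $\sigma_0$ meets $S_n$, the intersection point belongs to some $J\in\cP_n(\sigma_0)$. Then $\sigma=F^nJ$ meets $S$, and the same lemma gives $w_\sigma\ge c\,w_{\sigma_0}q_n(x_n')^{-2}$. This finishes the proof.
\end{proof}

It is convenient to pass to the cylinder $\T\times(-\pi/2,\pi/2)$, where $\T=\R/2\Z$, with coordinates $(y,\theta)$. It is the union of $D$ and the \emph{seam} $\sigma_*=\{y=1\}$. In these coordinates $R(y,\theta)=(-y,\theta)$ and $\Phi_s(y,\theta)=(y+s\tan\theta,\theta)$. The last formula defines a $\mu$-preserving flow for $s\in\R$.

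Let $\cJ_\ell^*$ be the family $\cJ_\ell$ together with the seam, to which we give weight one. Since $|A_\ell|\le3/2$, Proposition~\ref{p.jumps} implies that, whenever both values are defined,
\begin{equation}\label{eq.A}
|A_\ell(y+u,\theta)-A_\ell(y,\theta)|\le Cu+C\sum w_\sigma,\qquad u>0,
\end{equation}
where the sum is over the curves $\sigma\in\cJ_\ell^*$ which meet $[y,y+u]\times\{\theta\}$. Each of these curves meets each horizontal circle at most once. Together with \eqref{eq.weights}, this proves item (i) of Theorem~\ref{thm.B}.

For $s\in\R$ define
$$
X_{\ell,s}=\frac s{\cos\theta}+A_\ell\circ\Phi_{-s},\qquad Y_{\ell,s}=X_{\ell,s}\circ R=\frac s{\cos\theta}+A_\ell\circ R\circ\Phi_s .
$$
For $t>0$ let $T_\sigma$ be the strip $\bigcup_{s\le r\le s+t}\Phi_r\sigma$. By \eqref{eq.A},
\begin{equation}\label{eq.X}
|X_{\ell,s+t}-X_{\ell,s}|\le\frac{Ct}{\cos\theta}+C\sum_{\sigma\in\cJ_\ell^*}w_\sigma\one_{T_\sigma}.
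\end{equation}
In the parameters $(r,\theta)$, the area element of the strip is $|\sin\theta|\,dr\,d\theta$. Hence, for measurable $f\ge0$,
\begin{equation}\label{eq.strip}
\int_{T_\sigma}f\,d\mu\le\int_s^{s+t}\!\!\int_\sigma f\circ\Phi_r\,d\theta\,dr .
\end{equation}
Taking $f=1$ and using $\int d\mu/\cos\theta=2\pi$, we get
\begin{equation}\label{eq.L1}
\int|Y_{\ell,s+t}-Y_{\ell,s}|\,d\mu=\int|X_{\ell,s+t}-X_{\ell,s}|\,d\mu\le Ct .
\end{equation}
We stress that this constant is uniform for $\ell\ge\ell_-$.

\subsection{Dependence on the length}\label{ss.length}

From here to the end of Section~\ref{s.diff} we fix a compact interval $I$ with left endpoint $\ell_-$, and the constants may depend on $I$. The following lemma expresses the transversality between stable and unstable jumps.

\begin{lemma}\label{l.transversal}
Let $\gamma$ be a $u$-curve or the seam, and let $\ell,s,s+t\in I$ with $t>0$. Then
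$$
\int_\gamma|Y_{\ell,s+t}-Y_{\ell,s}|\cos^2\theta\,d\theta\le Ct .
$$
\end{lemma}

\begin{proof}
For $\sigma\in\cJ_\ell^*$ let $E_\sigma$ be the set of angles at which the point of $\gamma$ belongs to $RT_\sigma$. By \eqref{eq.X} and \eqref{eq.weights}, it suffices to show that $\int_{E_\sigma}\cos^2\theta\,d\theta\le Ct$.

Let $m_\gamma$ and $m_\sigma$ be the functions whose graphs are the two curves, with the convention that the function is identically zero for the seam. If $\theta\in E_\sigma$, there are $r\in[s,s+t]$ and $n\in\Z$ such that
\begin{equation}\label{eq.meet}
\frac{m_\gamma(\theta)+m_\sigma(\theta)}{\cos\theta}+r\tan\theta=n .
\end{equation}
If exactly one of the curves is the seam, then $n$ is odd and the first term has modulus less than $1$. Otherwise $n$ is even and the first term has modulus less than $2$. In all cases $|n|\le C/\cos\theta$. Moreover $n\theta>0$ if $n\ne0$, and $\ell_-|\tan\theta|<2$ if $n=0$.

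For fixed $n$, these last conditions define an interval in the common domain of $m_\gamma$ and $m_\sigma$. On this interval the function
$$
\varphi_n(\theta)=m_\gamma(\theta)+m_\sigma(\theta)+s\sin\theta-n\cos\theta
$$
has derivative at least $s\cos\theta+n\sin\theta\ge\tau_0$, by \eqref{eq.tau0}. Equation \eqref{eq.meet} implies $|\varphi_n|\le t$. So the angles which correspond to a given $n$ form a set of measure at most $2t/\tau_0$, on which $\cos^2\theta\le C(1+|n|)^{-2}$. Summing over $n$ gives the estimate. The strict monotonicity of $\varphi_n$ also shows that each $Y_{\ell,s}$ with $s\in I$ is defined on $\gamma$ off a countable set.
\end{proof}

Put $b_\ell=a_\ell\circ R$ and, for $s\in I$,
$$
B_{\ell,s}=\tau_s+b_\ell\circ\Phi_s,\qquad\beta_\ell=1/B_{\ell,\ell}.
$$
By \eqref{eq.tau} we have $B_{\ell,s}=Y_{\ell,s}+y\sin\theta$ on $D$. Hence, for $\ell,\ell',s\in I$,
\begin{equation}\label{eq.AY}
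A_{\ell'}+Y_{\ell,s}=a_{\ell'}+B_{\ell,s}\ge B_{\ell,s}\ge\tau_s\ge c/\cos\theta .
\end{equation}
Composing \eqref{eq.a} with the reversal and using \eqref{eq.rev}, we find
\begin{equation}\label{eq.b}
b_\ell=\frac1{\rho+\beta_\ell\circ\Psi}.
\end{equation}
Thus $(1,-\beta_\ell)$ spans the stable direction of $F_\ell$. By Lemma~\ref{l.curves}, $b_\ell$ is defined off a countable set on every $v$-curve, and so is $\beta_\ell$ on every $u$-curve.

\begin{proposition}\label{p.parameter}
Let $\ell,\ell'\in I$ and $t=|\ell'-\ell|$. Then $\int_\gamma|b_{\ell'}-b_\ell|\,d\theta\le Ct$ for every $v$-curve $\gamma$. Consequently $\int_D|b_{\ell'}-b_\ell|\,d\mu\le Ct$.
\end{proposition}

\begin{proof}
Below, $\tau$, $\Phi$, $F$, $q_n$ and $\cP_n$ refer to the parameter $\ell$. Put $\Delta=|\beta_{\ell'}-\beta_\ell|$ and consider the one-step error $e=|1/B_{\ell',\ell'}-1/B_{\ell',\ell}|$. By \eqref{eq.AY} we have $e\le C|Y_{\ell',\ell'}-Y_{\ell',\ell}|\cos^2\theta$. So Lemma~\ref{l.transversal} gives
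\begin{equation}\label{eq.e}
\int_\gamma e\,d\theta\le Ct\qquad\text{for every $u$-curve }\gamma .
\end{equation}
By \eqref{eq.b}, the functions $1/B_{\ell',\ell}$ and $\beta_\ell$ are the images of $\beta_{\ell'}\circ F$ and $\beta_\ell\circ F$ under the same M\"obius map
$$
u\mapsto\frac{\rho\circ\Phi+u}{1+\tau(\rho\circ\Phi+u)} .
$$
Therefore
$$
\Delta\le e+\frac{\Delta\circ F}{M},\qquad M=1+\tau(\rho\circ\Phi+\beta_\ell\circ F).
$$
Now $(DF)^{-1}(1,-\beta_\ell\circ F)=M\,(1,-\beta_\ell)$. Hence $\prod_{i<n}M\circ F^i$ is the first component of $(DF^n)^{-1}(1,-\beta_\ell\circ F^n)$, and this component is at least $q_n$. As $\Delta$ is bounded, iteration yields $\Delta\le\sum_{n\ge0}q_n^{-1}\,e\circ F^n$.

Integrate along a $u$-curve $\gamma$ and change variables on each arc of $\cP_n(\gamma)$. By \eqref{eq.q}, \eqref{eq.e} and Proposition~\ref{p.growth},
$$
\int_\gamma\Delta\,d\theta\le\sum_{n\ge0}\sum_{J\in\cP_n(\gamma)}\sup_Jq_n^{-2}\int_{F^nJ}e\,d\theta\le Ct .
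$$

Now let $\gamma$ be a $v$-curve. By \eqref{eq.b}, $|b_{\ell'}-b_\ell|\le\rho^{-2}\Delta\circ\Psi$. The map $\Psi$ sends each level set of $j$ in $\gamma$ onto a $u$-curve and expands the angle. So this level set contributes at most $C(1+|j|)^{-4}t$, and summing over $j$ proves the first assertion. The second follows by foliating $D$ with segments of slope $\tau_0$.
\end{proof}

Since $R$ preserves $\mu$, this proves item (ii) of Theorem~\ref{thm.B}.

\section{Differentiability results}\label{s.diff}

\subsection{A comparison formula}

For $\ell',s,\ell\in I$ define
$$
G(\ell',s,\ell)=\int\log(a_{\ell'}+B_{\ell,s})\,d\mu=\int\log(A_{\ell'}+Y_{\ell,s})\,d\mu ,
$$
and put $G_\ell(s)=G(\ell,s,\ell)$. The function $G_\ell$ is the integral which appears in item (iii) of Theorem~\ref{thm.B}.

\begin{lemma}\label{l.comparison}
For all $\ell,\ell'\in I$ we have $H(\ell')-H(\ell)=G(\ell',\ell',\ell)-G(\ell',\ell,\ell)$. In particular $H$ is Lipschitz on $I$.
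\end{lemma}

\begin{proof}
Put $\xi=(a_{\ell'}+\tau_{\ell'})\circ\Phi_{\ell'}^{-1}$ and $B=B_{\ell,\ell}\circ\Psi$. By \eqref{eq.a} and \eqref{eq.b}, $a_{\ell'}\circ\Psi=\xi/(1+\rho\xi)$ and $b_\ell=B/(1+\rho B)$. Hence
$$
\xi+b_\ell=\frac{1+\rho\xi}{1+\rho B}\,(a_{\ell'}+B_{\ell,\ell})\circ\Psi .
$$
The logarithm of each factor is integrable. Since $\Phi_{\ell'}$ and $\Psi$ preserve $\mu$, we obtain
$$
G(\ell',\ell',\ell)=H(\ell')-\int\log(1+\rho B)\,d\mu+G(\ell',\ell,\ell).
$$
The remaining integral does not depend on $\ell'$, and the choice $\ell'=\ell$ shows that it equals $H(\ell)$. The Lipschitz bound follows from \eqref{eq.AY} and \eqref{eq.L1}.
\end{proof}

\subsection{Second differences}

We use two simple estimates. First, if the four sums $P+Q$, $P'+Q$, $P+Q'$ and $P'+Q'$ are at least $c/\cos\theta$, then integrating the second derivative of the logarithm over a rectangle gives
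\begin{equation}\label{eq.cross}
\Big|\log\frac{(P'+Q')(P+Q)}{(P'+Q)(P+Q')}\Big|\le C\,|P'-P|\,|Q'-Q|\cos^2\theta .
\end{equation}
Second, for measurable $f\ge0$, combining \eqref{eq.X}, \eqref{eq.strip} and \eqref{eq.weights} gives
\begin{equation}\label{eq.bilinear}
\int|X_{\ell,s+t}-X_{\ell,s}|\,f\cos^2\theta\,d\mu\le Ct\Big(\int f\,d\mu+\sup_{\sigma,r}\int_\sigma(f\circ\Phi_r)\cos^2\theta\,d\theta\Big),
\end{equation}
where the supremum is over $\sigma\in\cJ_\ell^*$ and $r\in[s,s+t]$.

\begin{proposition}\label{p.frozen}
For all $\ell,\ell'\in I$,
$$
\big|H(\ell')-H(\ell)-\big(G_\ell(\ell')-G_\ell(\ell)\big)\big|\le C|\ell'-\ell|^2 .
$$
\end{proposition}

\begin{proof}
Put $t=|\ell'-\ell|$. By Lemma~\ref{l.comparison}, the quantity to be estimated is
$$
G(\ell',\ell',\ell)-G(\ell',\ell,\ell)-G(\ell,\ell',\ell)+G(\ell,\ell,\ell).
$$
By \eqref{eq.AY} and \eqref{eq.cross}, and after composing with $R$, its modulus is at most
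$$
C\int|X_{\ell,\ell'}-X_{\ell,\ell}|\,f\cos^2\theta\,d\mu,\qquad f=|b_{\ell'}-b_\ell| .
$$
We apply \eqref{eq.bilinear}. By Proposition~\ref{p.parameter}, $\int f\,d\mu\le Ct$. Let $\sigma\in\cJ_\ell^*$ and $r\in I$. Up to a countable set, $\Phi_r\sigma$ is a union of $v$-curves indexed by an integer $n$, and $\cos\theta\le C/(1+|n|)$ on the $n$-th curve. For a $u$-curve these are the images of the level sets of $k$. For the seam they are the curves $V_p$ of the parameter $r$. Proposition~\ref{p.parameter} now gives
$$
\int_\sigma(f\circ\Phi_r)\cos^2\theta\,d\theta\le Ct\sum_{n\in\Z}(1+|n|)^{-2},
$$
and the result follows.
\end{proof}

\begin{proposition}\label{p.second}
If $t>0$ and $\ell\pm t\in I$, then
$$
|G_\ell(\ell+t)-2G_\ell(\ell)+G_\ell(\ell-t)|\le Ct^2 .
$$
\end{proposition}

\begin{proof}
We omit the first index $\ell$ from $X$ and $Y$. It follows from the definitions that
$$
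X_r+Y_s=(A_\ell+Y_{r+s})\circ\Phi_{-r}.
$$
So, if $r+s\in I$, then $X_r+Y_s\ge c/\cos\theta$ and $\int\log(X_r+Y_s)\,d\mu=G_\ell(r+s)$. Take $r\in\{0,t\}$ and $s\in\{\ell-t,\ell\}$. By \eqref{eq.cross}, the modulus of the second difference is at most
$$
C\int|X_t-X_0|\,f\cos^2\theta\,d\mu,\qquad f=|Y_\ell-Y_{\ell-t}| .
$$
We have $\int f\,d\mu\le Ct$ by \eqref{eq.L1}. For $0\le r\le t$ we have $f\circ\Phi_r=|Y_{\ell+r}-Y_{\ell+r-t}|$, and both indices belong to $I$. By Lemma~\ref{l.transversal}, the supremum in \eqref{eq.bilinear} is at most $Ct$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorems~\ref{thm.A} and~\ref{thm.B}}

Apply Proposition~\ref{p.frozen} with $\ell'=\ell+t$ and with $\ell'=\ell-t$, and add the two estimates. By Proposition~\ref{p.second},
$$
|H(\ell+t)-2H(\ell)+H(\ell-t)|\le Ct^2\qquad\text{whenever }\ell\pm t\in I .
$$
The function $H$ is continuous by Lemma~\ref{l.comparison}. So $H+C\ell^2/2$ is convex and $H-C\ell^2/2$ is concave on $I$. Thus the second derivative of $H$ in the sense of distributions is a function bounded by $C$, and $H$ has a Lipschitz derivative in the interior of $I$. Since $I$ is arbitrary, Theorem~\ref{thm.A} follows from \eqref{eq.hH}.

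Items (i) and (ii) of Theorem~\ref{thm.B} were proved in Section~\ref{s.directions}. As $H$ is differentiable, Proposition~\ref{p.frozen}, applied on an interval containing $\ell$ in its interior, shows that $G_\ell$ is differentiable at $s=\ell$ with $G_\ell'(\ell)=H'(\ell)$. This is item (iii). \qed

\section{Long stadia and final comments}\label{s.long}

\subsection{Proof of Theorem~\ref{thm.C}}

Take $\ell_-=1$ and $\ell\ge7$, and let $|s-\ell|\le1$. Put $Z_s=A_\ell+A_\ell\circ R\circ\Phi_s$ and $E(u)=\log(1+u)-u$. Then $|Z_s|\le3$ and
$$
G_\ell(s)=\int\log\frac s{\cos\theta}\,d\mu+\frac1s\int Z_s\cos\theta\,d\mu+\int E\Big(\frac{Z_s\cos\theta}s\Big)\,d\mu .
$$
The first term has derivative $4/s$. The integral in the second term does not depend on $s$, because $R\circ\Phi_s$ preserves $\mu$ and $\theta$. So this term has derivative $O(\ell^{-2})$.

By \eqref{eq.L1}, $\int|Z_{s'}-Z_s|\,d\mu\le C|s'-s|$ with $C$ independent of $\ell$. Since $|E'(u)|\le2|u|$ for $|u|\le1/2$, the third term is Lipschitz in $s$ with constant $O(\ell^{-2})$. Item (iii) of Theorem~\ref{thm.B} gives $H'(\ell)=4/\ell+O(\ell^{-2})$. Integrating, $H(\ell)=4\log\ell+O(1)$. The formulas for $h'$ and $h_T'$ follow by differentiating \eqref{eq.hH}. \qed

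\subsection{Final comments}

\begin{remark}
Theorem~\ref{thm.A} does not extend to $\ell=0$. The disc has zero entropy, while $h(\ell)$ is bounded below by a multiple of $\sqrt\ell$ for small $\ell$, see \cite{Wo86,Ch91}.
\end{remark}

\begin{remark}
We do not decide whether $h$ is of class $C^2$. The bounds of Section~\ref{s.diff} involve orbits which hit two of the points where the arcs meet the segments. It is plausible that $h''$ jumps at lengths for which some orbit hits three of them, but we have not excluded cancellations between different orbits.
\end{remark}

\end{document}
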